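\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mp}{\mathcal{M}_p}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Rearranged eigenfunction expansions]{On the divergence of rearranged eigenfunction expansions in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a closed manifold of dimension at least three, with a generic metric having an elliptic closed geodesic, no ordering or grouping of the Laplace eigenfunctions gives convergent expansions in $L^p$ for any $p\neq2$. This applies to an open and dense set of the $9/16$-pinched metrics on the sphere. The main step is a rigidity theorem for idempotent Fourier multipliers which requires no regularity of the underlying set.
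\end{abstract}

\maketitle

\section{\textbf{Introduction and main results}}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, with Laplacian $\Delta$, and put $\Lambda=\sqrt{-\Delta}$. A \emph{truncation} is an operator
\[
Pf=\sum_{j\in E}\langle f,e_j\rangle e_j,
\]
where $E$ is a finite set and $\{e_j\}$ is any orthonormal basis of eigenfunctions. A sequence of truncations $P_N$ is \emph{exhausting} if $P_Nf\to f$ in $L^2$ for every $f\in L^2(M)$. The ranges need not be nested, and the basis may depend on $N$.

For $n\geq2$ and $p\neq2$ the usual partial sums $1_{[0,\lambda]}(\Lambda)$ are not uniformly bounded on $L^p$. On the torus this follows from Fefferman's theorem on the ball multiplier \cite{Fe}, and Mityagin \cite{Mi} and Kenig, Stanton and Tomas \cite{KST} obtained the general case by transplantation. On the torus, however, convergence for $1<p<\infty$ is restored by summing over cubes. Fefferman, Hajduk and Robinson \cite[Section 6]{FHR}, who were chiefly concerned with bounded domains, asked whether other eigenfunction expansions can be repaired by a good choice of the sets $E$. Acosta Babb \cite{AB} showed that this is possible on three special triangles; see \cite{ABR} for an approach by perturbation. The negative results we know of restrict either the sets or the exponent. On compact semisimple Lie groups, Stanton and Tomas \cite{ST} ruled out polyhedral sums for all $p\neq2$, and Giulini, Soardi and Travaglini \cite{GST} ruled out arbitrary finite sets of representations for $p$ above a threshold in $[3,4)$.

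We give a negative answer, for all truncations and all $p\neq2$, on open sets of metrics. Call a closed geodesic \emph{elliptic} if the eigenvalues of its linearized return map are simple and have modulus one. The smooth metrics on $M$ which have such a geodesic form an open set $\mathcal E(M)$ in the $C^\infty$ topology. It is never empty for $n\ge2$: use the metric $(1-\sum\alpha_j^2y_j^2)dt^2+|dy|^2$, with $t\in\R/\Z$ and distinct $\alpha_j\in(0,\pi)$, on an embedded solid torus.

\begin{theorem}\label{main}
Let $n\geq3$. For every metric in an open and dense subset of $\mathcal E(M)$, every $p\in[1,\infty]$ with $p\neq2$, and every exhausting sequence of truncations,
\begin{equation}\label{blowup}
\lim_{N\to\infty}\Vert P_N\Vert_{L^p\to L^p}=\infty .
\end{equation}
In particular no orthonormal basis of eigenfunctions is a Schauder basis of $L^p(M)$, in any order and with any bracketing.
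\end{theorem}

\begin{corollary}\label{sphere}
Let $n\geq3$. Among the metrics on $S^n$ with sectional curvatures in $(9/16,1)$, the conclusion of Theorem \ref{main} holds on an open and dense set.
\end{corollary}

The conditions on the metric are explicit. The first excludes local symmetries. Let $S$ be the scalar curvature.
\begin{enumerate}
\item[(A)] The map $\mathcal S=(S,\Delta S,\dots,\Delta^{2n}S):M\to\R^{2n+1}$ is an embedding.
\end{enumerate}
The other two concern one elliptic closed geodesic. Put $m=n-1$. Let $(t,y)\in\R\times\R^m$ be Fermi coordinates along the geodesic, with dual variables $(\tau,\eta)$. The return map $\mathcal R$ of the section $\{t=0\}\subset S^*M$ is symplectic in $(y,\eta)$. There are linear symplectic coordinates $(q_j,p_j)$ such that, with $z_j=q_j+ip_j$, the linear part of $\mathcal R$ is $z_j\mapsto e^{i\alpha_j}z_j$. Set
\[
Y_j=\nabla_\eta z_j\in\mathbb C^m,\qquad \ell_j(k)=\operatorname{Im}\big(\overline{Y_j\cdot k}\;Y_j\big)\in\R^m\quad(k\in\R^m),
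\]
where the dot product is bilinear. The integer $N_0=N_0(n)$ below is that of Lemma \ref{kam}.
\begin{enumerate}
\item[(B)] $l\cdot\alpha\notin2\pi\Z$ for $l\in\Z^m$, $0<|l|\leq N_0$, and the twist matrix in the Birkhoff normal form of $\mathcal R$ is invertible.
\item[(C)] The quadratic forms $|k|^2,|Y_1\cdot k|^2,\dots,|Y_m\cdot k|^2$ on $\R^m$ are linearly independent, and for some $k$ the vectors $\ell_j(k)$ span a space of dimension $m-1$.
\end{enumerate}

\begin{theorem}\label{explicit}
Let $n\geq3$. If $g$ satisfies {\rm(A)} and has an elliptic closed geodesic satisfying {\rm(B)} and {\rm(C)}, then $(\ref{blowup})$ holds for every $p\neq2$ and every exhausting sequence.
\end{theorem}

Since the sets $E$ are arbitrary, a scaling limit of the $P_N$ produces the indicator function of a set which is merely measurable. Lebedev and Olevskii \cite{LO} proved that a set whose indicator is an $L^p$ multiplier, $p\ne2$, is open up to a null set. This does not provide the tangent planes that the argument of \cite{Fe} needs, and we use the following theorem instead.

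Write $\Mp$ for the space of $L^p$ Fourier multipliers. A \emph{fold} is a map
\[
Q(\xi)=L\xi'+\xi_n^2\,v,\qquad \xi=(\xi',\xi_n)\in\R^{n-1}\times\R,
\]
where $L:\R^{n-1}\to\R^n$ is linear and injective and $v\notin\ran L$. A finite family $\mathcal Q$ of folds is \emph{admissible} if there is a two-dimensional subspace $\Pi\subset\R^n$ such that, for each $w\in\Pi\setminus\{0\}$, the vectors $v$ of the folds with $w\notin\ran L$ span $\R^n$. Let $\mathcal C(A)$ be the set of $G\in L^\infty(\R^n)$ such that
\[
\Vert G(c+Q(\cdot))\Vert_{\Mp}\leq A\quad\text{for all }Q\in\mathcal Q\text{ and almost all }c\in\R^n .
\]

\begin{theorem}\label{euclid}
Let $1<p<2$ and let $\mathcal Q$ be admissible. Every indicator function in $\mathcal C(A)$ is constant almost everywhere.
\end{theorem}

\begin{remark}
Some hypothesis on the metric is necessary, as flat tori show. Our results do not cover surfaces, manifolds with boundary, or metrics without an elliptic closed geodesic.
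\end{remark}

Section \ref{prelim} collects the tools, and Theorem \ref{euclid} is proved in Section \ref{peuclid}. In Section \ref{symbol} we attach an idempotent symbol to a bounded sequence of truncations. Sections \ref{pexplicit} and \ref{pmain} contain the proofs of the remaining results, and Section \ref{remarks} comments on the limits of the method.

\section{\textbf{Preliminary results}}\label{prelim}

Truncations are self-adjoint and have norm at most one on $L^2$. By duality and interpolation we may therefore assume $1<p<2$ throughout.

\subsection{Fourier multipliers}
The space $\Mp(\R^d)$ is a Banach algebra whose norm dominates the $L^\infty$ norm. The norm is invariant under invertible affine changes of variables, and is lower semicontinuous under bounded convergence in $L^1_{loc}$. For $\beta\in C_c^\infty$,
\begin{equation}\label{kernelLp}
\Vert\widehat{\beta G}\Vert_{L^p}\leq C_\beta\Vert G\Vert_{\Mp}.
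\end{equation}
We also use de Leeuw's theorem \cite{dL}. If $G$ is continuous and $T:\R^k\to\R^d$ is affine, then $G\circ T$ and its restriction to $\Z^k$ are multipliers on $L^p(\R^k)$ and $L^p(\mathbb T^k)$, with norms at most $\Vert G\Vert_{\Mp}$.

\subsection{Multipliers which are constant on parabolas}
The next lemma is proved by Fefferman's method \cite{Fe}. De la Salle \cite{dlS} has a closely related result for radial multipliers.

\begin{lemma}\label{parabola}
If $f$ is bounded and continuous on $\R$ and $f(\xi_1+\xi_2^2)\in\Mp(\R^2)$, then $f$ is constant.
\end{lemma}

\begin{proof}
Translating by $(-b^2,b)$ gives the symbols $f(\xi_1+2b\xi_2+\xi_2^2)$. By the Marcinkiewicz--Zygmund theorem they satisfy an $L^p(\ell^2)$ inequality. Replace $\xi_2$ by $\xi_2/R$, take $b=R\beta/2$, and let $R\to\infty$. For the operators $T_\beta$ with symbols $f(\xi_1+\beta\xi_2)$ we get
\begin{equation}\label{meyer}
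\Big\Vert\Big(\sum|T_{\beta_j}g_j|^2\Big)^{1/2}\Big\Vert_p\leq C\Big\Vert\Big(\sum|g_j|^2\Big)^{1/2}\Big\Vert_p .
\end{equation}
This persists if $f$ is replaced by $f(\lambda\,\cdot)$, $\lambda\neq0$. If $f$ is not constant, the support of $f^\vee$ contains a nonzero point, which we may then take to be $3$. So there is $\varphi\in C_c^\infty(0,1)$ with $f(D)\varphi\not\equiv0$ on $(2,\infty)$.

For each $\epsilon>0$, Besicovitch's construction (see \cite{Ke}) gives strips $S_j=\{0<x_2-\beta_jx_1-c_j<1/N\}$, $1\leq j\leq N$, which are disjoint in $\{x_1>2\}$ and whose union has area at most $\epsilon$ in $\{0<x_1<1\}$. For $g_j=\varphi(x_1)1_{S_j}$ we have $T_{\beta_j}g_j=(f(D)\varphi)(x_1)1_{S_j}$. Thus (\ref{meyer}) and H\"older's inequality give $\int_2^\infty|f(D)\varphi|^p\lesssim\epsilon^{1-p/2}$, a contradiction.
\end{proof}

\subsection{Multipliers of norm one}
We need an approximate form of a known property of contractive multipliers; see Shapiro \cite{Sha} and Benyamini and Lin \cite{BL}.

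\begin{lemma}\label{normone}
For each $\delta>0$ there is $\epsilon>0$ with the following property. If $\phi$ is continuous, $\Vert\phi\Vert_{\Mp}\leq1$, and $|\phi-1|\leq\epsilon$ at the points $a,b,c$, then $|\phi(a+b-c)-1|\leq\delta$.
\end{lemma}

\begin{proof}
Restrict $\phi$ to the points $c+l_1(a-c)+l_2(b-c)$, $l\in\Z^2$. By de Leeuw's theorem and compactness, it suffices to show that a contraction $T$ on $L^p(\mathbb T^2)$ with symbol $\mu$ and $\mu(0,0)=\mu(1,0)=\mu(0,1)=1$ has $\mu(1,1)=1$.

Let $z,w$ be the coordinate characters and $f=1+s(z+w)$, so that $Tf=f$. Put $g=|f|^{p-2}f$. Then $\langle f,T^*g\rangle=\Vert f\Vert_p\Vert g\Vert_{p'}$ and $\Vert T^*g\Vert_{p'}\leq\Vert g\Vert_{p'}$. By the equality case of H\"older's inequality, $T^*g=g$. The coefficient of $zw$ in $g=f^{p/2}\bar f^{\,p/2-1}$ is $\frac p2(\frac p2-1)s^2+O(s^4)$, which is nonzero for small $s>0$. Hence $\mu(1,1)=1$.
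\end{proof}

\subsection{Chords of a path}
A theorem of Stromquist and Woodall \cite{SW} implies that, given three nonatomic probability measures on an interval and $s\in[0,1]$, some union of at most three subintervals has measure $s$ for all of them. Let $\gamma:[0,T]\to\R^2$ be a polygonal path with $\gamma(0)=0$ and $|\gamma_1'|,|\gamma_2'|\leq1$. Apply the theorem to the normalizations of $dt$, $(2+\gamma_1')dt$ and $(2+\gamma_2')dt$. For every $s\in[0,1]$ we obtain $a_i,b_i\in[0,T]$ with
\begin{equation}\label{chord}
s\gamma(T)=\sum_{i=1}^3\big(\gamma(b_i)-\gamma(a_i)\big).
\end{equation}

\subsection{The wave kernel}
Fix $t_0>0$ smaller than a quarter of the injectivity radius. Let $\chi_1\in C_c^\infty(0,\infty)$ be real and $0<t_1<t_0$. The Hadamard parametrix and stationary phase (see \cite{So}) show that, for $t_1\le t\le t_0$ and $h\to0$, the kernel of $e^{it\Lambda}\chi_1(h\Lambda)$ is
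\begin{equation}\label{wave}
h^{-\frac{n+1}2}H(x,x')\,\kappa\Big(\frac{t-d}{h}\Big)+O\Big(h^{-\frac{n-1}2}\Big(1+\frac{|t-d|}{h}\Big)^{-2}\Big).
\end{equation}
Here $d=d(x,x')$ is the distance, $H$ is smooth, and $\kappa$ is a Schwartz function.

\subsection{Invariant tori}
We use the KAM theorem with Whitney-smooth dependence on the torus, due to P\"oschel \cite{Po}; see \cite{Sh} for symplectic maps. When it is applied to the Birkhoff normal form of a sufficiently high fixed order, it gives the following.

\begin{lemma}\label{kam}
There is $N_0=N_0(n)$ with the following property. Let $\mathcal R$ satisfy {\rm(B)} and let $B\subset(0,\infty)^m$ be a closed ball. For small $\epsilon>0$ there are a smooth embedding $\Phi_\epsilon:B\times\mathbb T^m\to\mathbb C^m$ and a closed set $\mathcal K_\epsilon\subset B$ of positive measure such that:
\begin{enumerate}
\item $\epsilon^{-1}\Phi_\epsilon(J,\theta)\to(\sqrt{J_j}\,e^{i\theta_j})_{j}$ in $C^2$ as $\epsilon\to0$;
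\item for $J\in\mathcal K_\epsilon$, the map $\Phi_\epsilon(J,\cdot)$ conjugates $\mathcal R$ to an ergodic translation of $\mathbb T^m$.
\end{enumerate}
\end{lemma}

\section{\textbf{Proof of Theorem \ref{euclid}}}\label{peuclid}

The class $\mathcal C(A)$ is preserved by translations, by averages of translates, and by the dilations $G\mapsto G(\lambda\,\cdot)$, $\lambda>0$. For continuous $G$ the defining bound holds for every $c$. Moreover
\begin{equation}\label{unfold}
-R^2v+Q\Big(\xi',R+\frac{\xi_n}{2R}\Big)=L\xi'+\xi_nv+\frac{\xi_n^2}{4R^2}\,v .
\end{equation}
Letting $R\to\infty$ shows that every continuous $G\in\mathcal C(A)$ has $\Vert G\Vert_{\Mp(\R^n)}\leq A$.

\subsection{Compactness}
We allow for errors in the next lemma, since it will also be applied on the manifold.

\begin{lemma}\label{compact}
Let $F_j$ be measurable functions on $\R^n$ with $|F_j|\leq1$. Suppose that for every $Q\in\mathcal Q$ there are smooth maps $Q_j(c,\xi)$, defined on sets exhausting $\R^{2n}$, and measurable functions $m_j(c,\xi)$ such that:
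\begin{enumerate}
\item $Q_j(c,\xi)\to c+Q(\xi)$ in $C^\infty_{loc}$;
\item $\Vert m_j(c,\cdot)\Vert_{\Mp}\leq A$ for almost every $c$;
\item $m_j-F_j\circ Q_j\to0$ in $L^1_{loc}(\R^{2n})$.
\end{enumerate}
Then a subsequence of $F_j$ converges in $L^2_{loc}$ to an element of $\mathcal C(A)$.
\end{lemma}

\begin{proof}
Fix one fold. Use (\ref{unfold}) with $R=R_j\to\infty$ slowly. By Fubini's theorem choose $c_j$, with $c_j+R_j^2v\to0$, at which (2) holds and the error in (3) is small. After a linear change of variables we obtain maps $\Theta_j\to\mathrm{id}$ in $C^\infty_{loc}$ and functions $G_j$ with
\[
\Vert G_j\Vert_{\Mp}\leq A,\qquad G_j-F_j\circ\Theta_j\to0\ \text{ in }L^1_{loc}.
\]
The hypotheses (1)--(3) remain true for $G_j$ and $\Theta_j^{-1}\circ Q_j$, and $F_j$ converges if $G_j$ does. So we may assume $\Vert F_j\Vert_{\Mp}\leq A$.

Let $\beta\in C_c^\infty$. By (\ref{kernelLp}),
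\[
\int_{|x|>R}|\widehat{\beta F_j}|^2\lesssim\sup_{|x|>R}|\widehat{\beta F_j}(x)|^{2-p}.
\]
For precompactness it is therefore enough to show that $\widehat{\beta F_j}(x_j)\to0$ whenever $|x_j|\to\infty$, along any subsequence. The vectors $v$ span $\R^n$, so we may assume that $|x_j\cdot v|\gtrsim|x_j|$ for one fold $Q$.

Take $\vartheta\in C_c^\infty(\R^n)$ with integral one. Substitute $Q_j(c,\xi)$ for the variable of integration, for each fixed $\xi$, and average against $\vartheta(\xi)$. By (3),
\[
\widehat{\beta F_j}(x_j)=\iint m_j(c,\xi)\,g_{j,c}(\xi)\,d\xi\,dc+o(1),
\]
where
\[
g_{j,c}=\vartheta\,\beta(Q_j)\,|\det\partial_cQ_j|\,e^{-ix_j\cdot Q_j}
\]
and $c$ ranges over a fixed bounded set. We have $\partial_{\xi_n}^2(x_j\cdot Q_j)=2x_j\cdot v+o(|x_j|)$. Van der Corput's lemma gives $\Vert\widehat{g_{j,c}}\Vert_\infty\lesssim|x_j|^{-1/2}$, while $\Vert\widehat{g_{j,c}}\Vert_2\lesssim1$. Since $p'>2$, it follows that $\Vert\widehat{g_{j,c}}\Vert_{p'}\to0$ uniformly in $c$. By (2), (\ref{kernelLp}) and Parseval's identity, the double integral tends to zero.

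Finally, if $F_j\to F$, then $m_j\to F(c+Q(\xi))$ in $L^1_{loc}$. Lower semicontinuity gives $F\in\mathcal C(A)$.
\end{proof}

\subsection{Functions invariant along a line}

\begin{lemma}\label{line}
If $G\in\mathcal C(A)$ is invariant under all translations along some $w\in\Pi\setminus\{0\}$, then $G$ is constant.
\end{lemma}

\begin{proof}
By mollification we may assume that $G$ is continuous. Consider a fold with $w\notin\ran L$, and write $w=Le+\lambda v$, where $\lambda\neq0$. By de Leeuw's theorem,
\[
(s,\xi_n)\mapsto G(c+sLe+\xi_n^2v)=G\big(c+(\xi_n^2-\lambda s)v\big)
\]
belongs to $\Mp(\R^2)$. Lemma \ref{parabola} shows that $G$ is invariant along $v$. These vectors $v$ span $\R^n$.
\end{proof}

\subsection{A recurrent path along the boundary}
Suppose that $F\in\mathcal C(A)$ is a nonconstant indicator function. By Lemma \ref{line} it has Lebesgue points $\xi^0,\xi^1$ with $F(\xi^0)=0$, $F(\xi^1)=1$ and $\xi^1-\xi^0\in\Pi$. Choose linear coordinates in which $\Pi=\R^2\times\{0\}$ and $\xi^1-\xi^0$ is the first basis vector.

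Fix $0\leq\psi\in C_c^\infty(\R^n)$ with $\int\psi=1$ and $\Vert\nabla\psi\Vert_1\leq1/2$. Let $\mathcal B$ be the set of functions
\[
b=u(1-u),\qquad u=G*\psi,
\]
where $G$ is an indicator function in $\mathcal C(A)$. These indicator functions form a compact subset of $L^2_{loc}$, by Lemma \ref{compact}. Hence $\mathcal B$ is compact for locally uniform convergence. It is translation invariant, uniformly Lipschitz, and contained in $\mathcal C(A+A^2)$. Since $G^2=G$,
\[
b(\xi)=\frac12\iint|G(\xi-\eta)-G(\xi-\eta')|^2\psi(\eta)\psi(\eta')\,d\eta\,d\eta' .
\]
Applying compactness to the dilates $G(R\,\cdot)$, we obtain
\begin{equation}\label{sparse}
\lim_{R\to\infty}\ \sup_{b\in\mathcal B}\ R^{-n}\int_{|\xi|<R}b=0 .
\end{equation}

By a \emph{path} we mean a self-avoiding sequence in $\Z^2\subset\Pi$ whose steps have length one in the maximum norm. Let $\mathcal X$ be the set of pairs $(b,\gamma)$, where $b\in\mathcal B$ and $\gamma(0)=0,\gamma(1),\dots$ is an infinite path on which $b\geq1/8$. This is a compact metrizable space.

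We claim that $\mathcal X$ is not empty. Fix an integer $T$ and take $G=F(\xi^0+\cdot/R)$, with $R$ a large integer. Then $u$ is close to $0$ on the left side of $\{0,\dots,R\}\times\{0,\dots,T\}$ and close to $1$ on its right side. Along a nearest-neighbour chain from left to right, $u$ changes by at most $1/2$ at each step. So every such chain contains a point with $1/4\leq u\leq3/4$, and there $b\geq1/8$. By planar duality, the set $\{b\geq1/8\}$ contains a path from the bottom to the top, which has at least $T$ steps. Translate its initial point to the origin and let $T\to\infty$. This proves the claim.

The shift
\[
(b,\gamma)\mapsto\big(b(\cdot+\gamma(1)),\ \gamma(\cdot+1)-\gamma(1)\big)
\]
is continuous on $\mathcal X$. By Birkhoff's theorem it has a uniformly recurrent point $(b,\gamma)$, that is, a point whose return times to each of its neighbourhoods have bounded gaps. We fix this point, and extend $\gamma$ to a polygonal path.

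\subsection{End of the proof}
The use of an extremal norm on an orbit closure in what follows is in the spirit of the It\^o--Amemiya proof \cite{IA} of Cohen's idempotent theorem.

Let $\mu$ be the norm of $b|_\Pi$ in $\Mp(\R^2)$, so that $1/8\leq\mu<\infty$. Three applications of Lemma \ref{normone} give $\epsilon>0$ with the following property. If $\phi$ is continuous, $\Vert\phi\Vert_{\Mp}\leq1$, and $|\phi-1|<\epsilon$ at $0$ and at $x_i,x_i'$ for $i=1,2,3$, then
\begin{equation}\label{sixfold}
\Big|\phi\Big(\sum_{i=1}^3(x_i-x_i')\Big)\Big|\geq\frac12 .
\end{equation}
Choose Schwartz functions $f,g$ on $\R^2$, with $\Vert f\Vert_p=\Vert g\Vert_{p'}=1$ and $\widehat f$ compactly supported, such that
\[
\phi(\xi):=\mu^{-1}\big\langle b(\xi+D)f,g\big\rangle,\qquad\xi\in\Pi,
\]
satisfies $|\phi(0)-1|<\epsilon$. The multiplier $(\xi,\eta)\mapsto b(\xi+\eta)$ on $\Pi\times\Pi$ has norm $\mu$. Testing it on tensor products with $f$ and $g$ shows that $\Vert\phi\Vert_{\Mp}\leq1$.

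By uniform recurrence, the integers $t$ with $|\phi(\gamma(t))-1|<\epsilon$ have bounded gaps. So (\ref{chord}) and (\ref{sixfold}) show that every point $s\gamma(T)$, with $0\leq s\leq1$ and $T>0$, lies within a fixed distance of a point where $|\phi|\geq1/2$. Now $\phi$ is the convolution of the nonnegative function $b|_\Pi$ with a bounded function of compact support. Hence there are $c_0>0$ and a disc $D\subset\Pi$ such that
\[
\int_Db(\xi+s\gamma(T))\,d\xi\geq c_0\qquad\text{for all }s\in[0,1],\ T>0 .
\]
Put $b_T(\xi)=\int_0^1b(\xi+s\gamma(T))\,ds$ for $\xi\in\R^n$. Since $\gamma$ is self-avoiding, $|\gamma(T)|\to\infty$. Along a subsequence, $\gamma(T)/|\gamma(T)|\to w\in\Pi$ and $b_T\to b_\infty$ locally uniformly. The limit belongs to $\mathcal C(A+A^2)$, is invariant along $w$, and satisfies $\int_Db_\infty\geq c_0$. By Lemma \ref{line} it is a positive constant. But $b_\infty$ is a limit of averages of elements of $\mathcal B$, so this contradicts (\ref{sparse}). \qed

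\section{\textbf{The symbol of a sequence of truncations}}\label{symbol}

Fix $\chi\in C_c^\infty(0,\infty)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[1/2,2]$. Let $\Op_h$ be a semiclassical quantization, continuous in $h$, which takes real symbols to self-adjoint operators. We refer to \cite{Zw} for the standard calculus.

\begin{proposition}\label{limit}
Assume {\rm(A)}. Let $P=P_N$ be truncations with $\Vert P\Vert_{L^p\to L^p}\leq A_0$, and let $h=h_N\to0$. After passing to a subsequence, there is $a\in L^\infty(T^*M)$ such that
\begin{equation}\label{defa}
(2\pi h)^n\tr\big(P\Op_h(\beta)\big)\to\int a\beta,\qquad\beta\in C_c^\infty(T^*M\setminus0),
\end{equation}
with the following properties.
\begin{enumerate}
\item $a$ is invariant under the geodesic flow.
\item $a\in\{0,1\}$ almost everywhere on $\{1/2<|\xi|<2\}$.
\item $\Vert a(x,\xi)\chi(|\xi|)\Vert_{\Mp(T_x^*M)}\leq CA_0$ for almost every $x$, with $C$ depending only on $M,g,p,\chi$.
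\end{enumerate}
\end{proposition}

As $0\leq P\leq1$, a subsequential limit (\ref{defa}) exists and satisfies $0\leq a\leq1$. Property (1) follows from Egorov's theorem, because $P$ commutes with $e^{it\Lambda}$.

The main point is (2), for which we must show that no mass escapes from the diagonal. This is an asymptotic form of the principle that suitable operators intertwining Laplacians come from isometries; compare \cite{ABE}.

Let $K$ be the kernel of $P\chi(h\Lambda)$, and put $u=h^{n/2}K$. Since $K(\cdot,y)=P\chi(h\Lambda)\delta_y$, we have
\begin{equation}\label{Kbounds}
\Vert K(\cdot,y)\Vert_p\lesssim h^{-n/p'},\qquad\Vert K(\cdot,y)\Vert_2\lesssim h^{-n/2},\qquad|K|\lesssim h^{-n},
\end{equation}
and the same bounds hold with the variables exchanged. In particular $u$ is bounded in $L^2(M\times M)$. For two points $z=(x,y)$ and $z'=(x',y')$ we write $d=d(x,x')$ and $d'=d(y,y')$.

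\subsection{A correlation estimate}

\begin{lemma}\label{corr}
Suppose that $w=w_h$ satisfies $\Vert w\Vert_2\lesssim1$, $\Vert w\Vert_1\lesssim h^{n/2}$ and $|\langle u,w\rangle|\gtrsim1$. Then there are $\rho\in C_c^\infty(0,t_0)$, a smooth function $H$, and a Schwartz function $\kappa_1$ such that, for small $h$,
\begin{equation}\label{corrform}
\Big|h^{-n}\iint\rho(d)\,H(x,x')\overline{H(y,y')}\,\kappa_1\Big(\frac{d-d'}h\Big)w(z')\overline{w(z)}\,dz\,dz'\Big|\gtrsim1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $V_t=e^{it(\Lambda_x-\Lambda_y)}$ and $Z=\tilde\chi(h\Lambda_x)\tilde\chi(h\Lambda_y)$, where $\tilde\chi\in C_c^\infty(0,\infty)$ is real and equals one on the support of $\chi$. Then $V_tZu=u$. Take $0\le\rho_0\in C_c^\infty(0,t_0)$ with integral one, and let $\rho_1$ be its autocorrelation. Then
\[
1\lesssim|\langle u,w\rangle|^2\lesssim\Big\Vert\int\rho_0(t)V_tZw\,dt\Big\Vert_2^2=2\operatorname{Re}\int_0^{t_0}\rho_1(t)\langle V_tZ^2w,w\rangle\,dt .
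\]
The integrand is bounded, so we may replace $\rho_1$ by a function $\rho\in C_c^\infty(0,t_0)$. By (\ref{wave}) with $\chi_1=\tilde\chi^2$, the operator $\int\rho(t)V_tZ^2\,dt$ has the kernel displayed in (\ref{corrform}), with $\kappa_1(s)=\int\kappa(\sigma)\overline{\kappa(\sigma+s)}\,d\sigma$, up to a uniform error $O(h^{1-n})$. This error contributes $O(h^{1-n}\Vert w\Vert_1^2)=O(h)$.
\end{proof}

\subsection{Concentration near the diagonal}

\begin{lemma}\label{tight}
We have $\displaystyle\lim_{R\to\infty}\limsup_{h\to0}\int_{d(x,y)>Rh}|u|^2=0$.
\end{lemma}

\begin{proof}
Suppose not. Along a subsequence there are $R_h\to\infty$ such that $|u|^2$ has mass $\gtrsim1$ on $\{d(x,y)>R_hh\}$. By (\ref{Kbounds}), its mass on $\{|K|<\eta h^{-n}\}$ is $O(\eta^{2-p})$. Fix $\eta$ small and put
\[
\Omega=\{d(x,y)>R_hh,\ |K|\geq\eta h^{-n}\},\qquad\nu=h^{-n}1_\Omega\,dx\,dy .
\]
On $\Omega$ the measures $\nu$ and $|u|^2dx\,dy$ are comparable. Thus $\nu(\Omega)\approx1$, and both marginals of $\nu$ have uniformly bounded densities.

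Let $E=E_h\subset\Omega$ satisfy $\nu(E)\gtrsim1$. Lemma \ref{corr}, with $w=u1_E$, gives constants $t_1,C_1>0$ such that
\begin{equation}\label{pairs}
(\nu\times\nu)\big\{(z,z')\in E\times E:\ t_1\leq d\leq t_0,\ |d-d'|\leq C_1h\big\}\gtrsim1 .
\end{equation}

\emph{Step 1: part of $\Omega$ lies near a graph.} Take $E=\Omega$, and call the pairs in (\ref{pairs}) related. By H\"older's inequality, the tuples $(z,z_1,\dots,z_n)$ in which $z$ is related to every $z_i=(x_i,y_i)$ have $\nu^{n+1}$-measure $\gtrsim1$. Since the marginals have bounded densities, this remains true if we also require both determinants
\[
\det\big(\nabla_xd(x,x_i)\big)_{i},\qquad\det\big(\nabla_yd(y,y_i)\big)_{i}
\]
to exceed a small constant in absolute value. Fix $z_1,\dots,z_n$, depending on $h$, such that the set $E'$ of remaining points $z$ has $\nu(E')\gtrsim1$.

Pass to a subsequence along which $z_i\to(\bar x_i,\bar y_i)$, and restrict $E'$ to a small neighbourhood of a point in the support of a weak limit of $\nu|_{E'}$. By the inverse function theorem, the equations
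\begin{equation}\label{trilat}
d(\phi_h(x),y_i)=d(x,x_i),\qquad1\leq i\leq n,
\end{equation}
define diffeomorphisms $\phi_h$ from a fixed small ball $U$ onto their images. They converge in $C^\infty$ to a diffeomorphism $\phi$, and $d(y,\phi_h(x))\lesssim h$ on $E'$.

Now apply (\ref{pairs}) to $E'$. It gives subsets of $U\times U$, of measure $\gtrsim1$, on which $1\lesssim d(x,x')\leq t_0$ and
\begin{equation}\label{almostiso}
d(\phi_h(x),\phi_h(x'))=d(x,x')+O(h).
\end{equation}
The set $\Sigma$ of pairs which belong to infinitely many of these subsets has positive measure.

\emph{Step 2: $\phi$ is the identity.} We use repeatedly that a smooth function vanishes to infinite order at almost every point of its zero set. On $\Sigma$ we have $d(\phi(x),\phi(x'))=d(x,x')$. Differentiate this in $x$. For $x$ in a set of positive measure, $d\phi_x$ then preserves the length of a positive measure set of unit covectors, and so is an isometry.

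Therefore $\phi^*g-g$ vanishes to infinite order on a set of positive measure. On that set $\mathcal S(\phi(x))=\mathcal S(x)$, so $\phi(x)=x$ by (A). By (\ref{trilat}), the functions $d(\cdot,\bar x_i)$ and $d(\cdot,\bar y_i)$ agree at some point together with their gradients. Hence $\bar x_i=\bar y_i$. Since $U$ is connected, (\ref{trilat}) now gives $\phi=\mathrm{id}$ on $U$.

\emph{Step 3: the first order term.} Let $\epsilon_h=\max_id(x_i,y_i)$, which tends to zero. In local coordinates $\phi_h-\mathrm{id}=O(\epsilon_h)$ in $C^\infty$. Since $d(x,y)>R_hh$ on $E'$, it follows that $\epsilon_h/h\to\infty$. Pass to a subsequence, redefining $\Sigma$ accordingly, so that
\[
(\phi_h-\mathrm{id})/\epsilon_h\to X\ \text{ in }C^\infty,\qquad(y_i-x_i)/\epsilon_h\to X_i,
\]
where the $X_i$ are not all zero. Dividing (\ref{almostiso}) by $\epsilon_h$ gives
\[
\langle X(x),\nabla_xd\rangle+\langle X(x'),\nabla_{x'}d\rangle=0\quad\text{on }\Sigma .
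\]
Differentiate in $x$ along the geodesic through $x$ and $x'$, with direction $\omega$ at $x$. The second term is constant, so $\langle\nabla_\omega X,\omega\rangle=0$ for almost every pair in $\Sigma$.

Thus $\mathcal L_Xg$ vanishes to infinite order on a set of positive measure. There $d\mathcal S(X)=0$, so $X=0$ by (A). The first order term of (\ref{trilat}) then shows that $X_i$ is orthogonal to a positive measure set of directions at $\bar x_i$. Hence every $X_i$ is zero, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{limit}}
On $TM$ define $k_h(x,V)=h^nK(x,\exp_xhV)$ for $|V|<t_0/h$, and $k_h=0$ otherwise. These functions are bounded in $L^2(TM)$. By (\ref{defa}) they converge weakly to the function $k$ determined by
\[
\int k(x,V)e^{iV\cdot\xi}\,dV=a(x,\xi)\chi(|\xi|).
\]
We show that the convergence is strong; this step is a form of velocity averaging. By Lemma \ref{tight} it suffices to show that $r_h=(k_h-k)1_{|V|\leq R}$ tends to zero in $L^2$ for each $R$.

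Define $w(x,\exp_xhV)=h^{-n/2}r_h(x,V)$. Then $\Vert w\Vert_1\lesssim h^{n/2}$ and $\langle u,w\rangle=\Vert r_h\Vert_2^2+o(1)$. If this stays bounded below along a subsequence, then (\ref{corrform}) holds. However, for $|V|,|V'|\leq R$ and $d$ in the support of $\rho$,
\[
(d-d')/h\to-\langle V,\nabla_xd\rangle-\langle V',\nabla_{x'}d\rangle
\]
uniformly. So the expression inside the absolute value in (\ref{corrform}) equals $\langle Tr_h,r_h\rangle+o(1)$, where $T$ is a fixed operator with a bounded kernel on a set of finite measure. Since $T$ is compact and $r_h\to0$ weakly, this tends to zero. The contradiction proves strong convergence.

Because $P$ is an orthogonal projection commuting with $\Lambda$, we have $\Vert K\Vert_2^2=\tr(P\chi^2(h\Lambda))$. In the limit this gives $\int a^2\chi^2=\int a\chi^2$. As $0\leq a\leq1$, (2) follows.

For (3), take $f_1,f_2\in C_c^\infty(\R^n)$. Using a local orthonormal frame, put $f_{i,x}(\exp_xhV)=f_i(V)$. Then
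\[
h^{-n}\big|\langle P\chi(h\Lambda)f_{1,x},f_{2,x}\rangle\big|\leq CA_0\Vert f_1\Vert_p\Vert f_2\Vert_{p'} .
\]
By the strong convergence of $k_h$, the left side converges in $L^1_{loc}(dx)$ to $|\langle(a\chi)(x,D)f_1,f_2\rangle|$, where $x$ is frozen in the symbol. Letting $f_1,f_2$ run through a countable dense set proves (3). \qed

\section{\textbf{Proof of Theorem \ref{explicit}}}\label{pexplicit}

The plan is to find an admissible family of folds along the caustics of one invariant torus, and then to rescale the symbol about that torus.

\subsection{Folds in the linearized problem}
Use the coordinates $(\sigma,\eta)$ on the fibres, and consider
\[
\Psi_0(y;\sigma,\eta)=\Big(\sigma+\tfrac12|\eta|^2+q(y),\ |z_1|^2,\dots,|z_m|^2\Big),
\]
where $q$ is a quadratic form and $z_j=z_j(y,\eta)$. For $k\in\R^m$ write $u_j=Y_j\cdot k$ and
\[
v(k)=\big(\tfrac12|k|^2,|u_1|^2,\dots,|u_m|^2\big).
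\]
The fibre $\{y=0\}$ is Lagrangian, which means that $\sum_j\ell_j(k)=0$. By (C), for $k$ in an open dense set all the $u_j$ are nonzero and the $\ell_j(k)$ have rank $m-1$. Also by (C), we can choose $k^1,\dots,k^n$ in this set so that the vectors $v(k^i)$ form a basis of $\R^n$.

Let $k$ be one of the $k^i$, and consider the torus $z_j=\sqrt{J_j}e^{i\theta_j}$. The fibre derivative $d_\xi\Psi_0$ annihilates the vector $\tilde k=(k_0,k)$ exactly when
\begin{equation}\label{foldeq}
k_0+\eta\cdot k=0,\qquad\cos(\theta_j-\arg u_j)=0\quad(1\leq j\leq m).
\end{equation}
This system in $(k_0,\theta)$ has $2^m$ solutions, all nondegenerate. They are given by $\theta_j=\arg u_j+\varsigma_j\pi/2$, with $\varsigma\in\{\pm1\}^m$. At such a point $\frac12\partial_{\tilde k}^2\Psi_0=v(k)$, and
\[
d_\eta|z_j|^2=2\varsigma_j\sqrt{J_j}\,|u_j|^{-1}\ell_j(k).
\]
Since the $\ell_j(k)$ have rank $m-1$ and sum zero,
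\begin{equation}\label{range}
\ran d_\xi\Psi_0=\R\times\Big\{w\in\R^m:\ \sum_j\varsigma_j|u_j|J_j^{-1/2}w_j=0\Big\}.
\end{equation}
Choose a closed ball $B\subset(0,\infty)^m$ on which $\sum_j\varsigma_j|u_j|^3J_j^{-1/2}\neq0$, for all $k^i$ and all $\varsigma$. Then $v(k)$ does not lie in the hyperplane (\ref{range}).

For each $J\in B$ we have thus obtained $n2^m$ folds, in which $L$ is the restriction of $d_\xi\Psi_0$ to a complement of $\tilde k$, and $v=v(k)$. Since $m\geq2$, there is a plane $\Pi\subset\{0\}\times\R^m$. For each $i$, no nonzero vector of $\Pi$ lies in the hyperplanes (\ref{range}) for all $\varsigma$. Hence the family is admissible. It stays admissible under small perturbations, uniformly for $J\in B$.

\subsection{Folds on an invariant torus}
Apply Lemma \ref{kam} to the ball $B$. Let $\mathcal U\subset T^*M\setminus0$ be the cone over a short flow box through $\Phi_\epsilon(B\times\mathbb T^m)$. Extend $J$ and $\theta$ to $\mathcal U$ so that they are homogeneous of degree zero and constant along the flow. Define the smooth submersion
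\[
\Psi=\big((|\xi|-1)/\epsilon^2,\ J\big):\mathcal U\to\R^n .
\]
At $t=0$, replace $(y,\tau,\eta)$ by $(\epsilon y,1+\epsilon^2\sigma,\epsilon\eta)$. This change of variables is affine on the fibres. In Fermi coordinates,
\[
|\xi|=1+\epsilon^2\big(\sigma+\tfrac12|\eta|^2+q(y)\big)+O(\epsilon^3)
\]
for some quadratic form $q$. So, by Lemma \ref{kam}, $\Psi\to\Psi_0$ in $C^2$ on bounded sets as $\epsilon\to0$.

Fix $\epsilon$ small. Let $J^0$ be a density point of $\mathcal K_\epsilon$ in the interior of $B$, and put $I^0=(0,J^0)$. By the implicit function theorem the solutions of (\ref{foldeq}) persist. We obtain an admissible family $\mathcal Q$ with the following property. For each $Q=(L,v)\in\mathcal Q$ there are a point $(x_*,\xi_*)\in\Psi^{-1}(I^0)$ and a basis $e_1,\dots,e_{n-1},\tilde k$ of $T_{x_*}^*M$ such that, at this point,
\[
\partial_{e_l}\Psi\ \text{is the $l$th column of }L,\qquad\partial_{\tilde k}\Psi=0,\qquad\tfrac12\partial_{\tilde k}^2\Psi=v .
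\]

Choose a common complement of the two $n$-dimensional spaces $\ker d\Psi$ and $\{dx=0\}$ at $(x_*,\xi_*)$. It gives a right inverse $c\mapsto(S_1c,S_2c)$ of $d\Psi$ with $S_1$ invertible. In cotangent coordinates put
\[
Z_\delta(c,\xi)=\Big(x_*+\delta S_1c,\ \ \xi_*+\delta S_2c+\delta\sum_{l<n}\xi_le_l+\sqrt\delta\,\xi_n\tilde k\Big).
\]
This map is an affine isomorphism of $\R^{2n}$. By Taylor's formula,
\begin{equation}\label{taylor}
Q_\delta:=\delta^{-1}(\Psi\circ Z_\delta-I^0)\to c+Q(\xi)\quad\text{in }C^\infty_{loc}\text{ as }\delta\to0 .
\end{equation}

\subsection{End of the proof}
Suppose that (\ref{blowup}) fails. After passing to a subsequence, we have an exhausting sequence with $\Vert P_N\Vert_{L^p\to L^p}\leq A_0$.

Fix $0\leq\beta\in C_c^\infty(\R^n)$ with integral one. For small $\delta$ let $\beta_\delta$ be the product of $\beta((\Psi-I^0)/\delta)$ with a fixed nonnegative bump function of the flow time, normalized to have integral one on $T^*M$. Consider the continuous function
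\[
h\mapsto(2\pi h)^n\tr\big(P_N\Op_h(\beta_\delta)\big).
\]
For fixed $N$ it tends to $0$ as $h\to0$, since $P_N$ has finite rank. For fixed $h$ it tends to $1+O_\delta(h)$ as $N\to\infty$, since the sequence is exhausting. So there are $h_N\to0$ at which it equals $1/2$ for all large $N$. Proposition \ref{limit} gives a symbol $a_\delta$ with
\begin{equation}\label{half}
\int a_\delta\beta_\delta=\frac12 .
\end{equation}
The multiplier bound $A=CA_0$ for $a_\delta$ does not depend on $\delta$.

The function $a_\delta$ is invariant under the flow, and the tori over $\mathcal K_\epsilon$ are ergodic. Hence $a_\delta=f_\delta\circ\Psi$ almost everywhere on $\{J\in\mathcal K_\epsilon,\ 1/2<|\xi|<2\}$, for some indicator function $f_\delta$. Extend $f_\delta$ by zero and put
\[
F_\delta(I)=f_\delta(I^0+\delta I),\qquad m_\delta=(a_\delta\chi)\circ Z_\delta .
\]
As $S_1$ is invertible, Proposition \ref{limit} gives $\Vert m_\delta(c,\cdot)\Vert_{\Mp}\leq A$ for almost every $c$. As $J^0$ is a density point and (\ref{taylor}) holds, $m_\delta-F_\delta\circ Q_\delta\to0$ in $L^1_{loc}$.

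By Lemma \ref{compact}, a subsequence of $F_\delta$ converges in $L^2_{loc}$ to an indicator function $F\in\mathcal C(A)$. Liouville measure has a smooth positive density in the coordinates given by $\Psi$, $\theta$ and the flow time. Therefore (\ref{half}) yields $\int F\beta=1/2$. So $F$ is not constant, which contradicts Theorem \ref{euclid}. \qed

\section{\textbf{Proof of Theorem \ref{main} and Corollary \ref{sphere}}}\label{pmain}

An elliptic closed geodesic persists under perturbation of the metric, and (A), (B), (C) are open conditions. By Theorem \ref{explicit}, it remains to show that each of them can be achieved by a $C^\infty$-small perturbation of a metric in $\mathcal E(M)$.

\subsection{Condition (A)}
Under a conformal change $e^{2\sigma}g$, the first variation of $\Delta^lS$ is $-2(n-1)\Delta^{l+1}\sigma$ plus terms of lower order in $\sigma$. Hence the map which takes a sufficiently high jet of the metric at a point to the $1$-jet of $\mathcal S$ at that point is a submersion. Failure of $d\mathcal S$ to be injective has codimension $n+2>n$. Coincidence of the values of $\mathcal S$ at two distinct points has codimension $2n+1>2n$. By the multijet transversality theorem, (A) holds on a dense set.

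\subsection{Condition (B)}
We use the theorem of Klingenberg and Takens \cite{KT}, completed by Anosov \cite{An}. Given an open, dense, conjugation invariant set of $r$-jets of symplectic maps, a residual set of metrics has the return map of every prime closed geodesic in that set. Apply this to the jets whose linear part has simple eigenvalues and which, if elliptic, satisfy (B).

\subsection{Condition (C)}
Let $\mathbf Y$ be the matrix with rows $Y_j$. By conjugating the linearized return map in $Sp(2m,\R)$, we can obtain every $\mathbf Y$ which maps $\R^m$ onto a Lagrangian subspace of $\mathbb C^m$. In particular we can obtain $\mathbf Y=UD$, with $U$ unitary and $D\in GL_m(\R)$.

One such matrix satisfies (C). Let $\mathbf 1=(1,\dots,1)$, let $\mathbf e_j$ be the standard basis of $\R^m$, and take $U=\exp(is\mathbf 1\mathbf 1^T)$ with $s>0$ small. For $D=I$ the forms $|Y_j\cdot k|^2$ are close to $k_j^2$, and so are independent. Also
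\[
\ell_j(\mathbf 1)=s(\mathbf 1-m\mathbf e_j)+O(s^2),
\]
so these vectors have rank $m-1$. Both properties are unaffected by $D$. Since $m<m(m+1)/2$, we can choose $D$ so that $|k|^2$ is not in the span of the forms $|Y_j\cdot k|^2$.

Condition (C) is the nonvanishing of certain polynomials in the conjugating matrix, and $Sp(2m,\R)$ is connected. Hence the elliptic matrices which violate (C) form a semialgebraic set with empty interior in $Sp(2m,\R)$. Let $\mathcal P$ be a polynomial which vanishes on this set but on no open subset of the group.

Choose a short arc of the geodesic which avoids self-intersections and the point $t=0$. Let $W(t)$ be a symmetric matrix function supported in this arc. Subtracting $s\langle W(t)y,y\rangle dt^2$, cut off near the arc, from $g$ preserves the geodesic and adds $sW$ to the curvature matrix in the Jacobi equation. The linearized return maps obtained in this way contain an open subset of $Sp(2m,\R)$, by the Franks lemma of \cite{LRR}. So $W$ can be chosen such that $\mathcal P$ does not vanish at the return map for $s=1$. The return map is real analytic in $s$. Hence $\mathcal P$ does not vanish for arbitrarily small $s$, and then (C) holds. This proves Theorem \ref{main}. \qed

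\subsection{Proof of Corollary \ref{sphere}}
Ballmann, Thorbergsson and Ziller \cite{BTZ} proved that a metric on $S^n$ with curvatures in $[9/16,1]$ has a closed geodesic whose linearized return map has all its eigenvalues on the unit circle. For the residual set of metrics used for (B), these eigenvalues are simple. So $\mathcal E(S^n)$ is dense among the metrics in question, and Theorem \ref{main} applies. \qed

\section{\textbf{Additional remarks}}\label{remarks}

The assumption $n\geq3$ is essential to this proof. The radial direction lies in $\ran L$ for every fold constructed in Section \ref{pexplicit}, so the plane $\Pi$ has to avoid it, which is impossible when $n=2$. This reflects an actual difference. On a surface, the cone over the region between two invariant tori meets a typical fibre in finitely many sectors, and the indicator function of a sector is a multiplier for all $1<p<\infty$. One would have to exclude only the jumps in the radial direction, and the recurrent path of Section \ref{peuclid} may run along the side of a sector. We have not settled this case.

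For Euclidean domains, condition (A) fails. An analogue of Theorem \ref{explicit} near a stable periodic billiard orbit would require a version of Lemma \ref{tight} which uses reflection at the boundary. We do not prove such a version here.

\begin{thebibliography}{99}

\bibitem{AB} R. L. Acosta Babb, \emph{The $L^p$ convergence of Fourier series on triangular domains}, arXiv:2202.07641.

\bibitem{ABR} R. L. Acosta Babb and J. C. Robinson, \emph{$L^p$ continuity of eigenprojections for 2-d Dirichlet Laplacians under perturbations of the domain}, arXiv:2401.10066.

\bibitem{An} D. V. Anosov, \emph{On generic properties of closed geodesics}, Math. USSR-Izv. \textbf{21} (1983), 1--29.

\bibitem{ABE} W. Arendt, M. Biegert and A. F. M. ter Elst, \emph{Diffusion determines the manifold}, J. Reine Angew. Math. \textbf{667} (2012), 1--25.

\bibitem{BTZ} W. Ballmann, G. Thorbergsson and W. Ziller, \emph{Closed geodesics on positively curved manifolds}, Ann. of Math. \textbf{116} (1982), 213--247.

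\bibitem{BL} Y. Benyamini and P.-K. Lin, \emph{Norm one multipliers on $L^p(G)$}, Ark. Mat. \textbf{24} (1986), 159--173.

\bibitem{Fe} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. \textbf{94} (1971), 330--336.

\bibitem{FHR} C. L. Fefferman, K. W. Hajduk and J. C. Robinson, \emph{Simultaneous approximation in Lebesgue and Sobolev norms via eigenspaces}, Proc. London Math. Soc. \textbf{125} (2022); arXiv:1904.03337.

\bibitem{GST} S. Giulini, P. M. Soardi and G. Travaglini, \emph{A Cohen type inequality for compact Lie groups}, Proc. Amer. Math. Soc. \textbf{77} (1979), 359--364.

\bibitem{IA} T. It\^o and I. Amemiya, \emph{A simple proof of the theorem of P. J. Cohen}, Bull. Amer. Math. Soc. \textbf{70} (1964), 774--776.

\bibitem{Ke} U. Keich, \emph{On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. \textbf{31} (1999), 213--221.

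\bibitem{KST} C. E. Kenig, R. J. Stanton and P. A. Tomas, \emph{Divergence of eigenfunction expansions}, J. Funct. Anal. \textbf{46} (1982), 28--44.

\bibitem{KT} W. Klingenberg and F. Takens, \emph{Generic properties of geodesic flows}, Math. Ann. \textbf{197} (1972), 323--334.

\bibitem{LRR} A. Lazrag, L. Rifford and R. O. Ruggiero, \emph{Franks' lemma for $C^2$-Ma\~n\'e perturbations of Riemannian metrics and applications to persistence}, J. Mod. Dyn. \textbf{10} (2016), 379--411.

\bibitem{LO} V. Lebedev and A. Olevskii, \emph{Idempotents of Fourier multiplier algebra}, Geom. Funct. Anal. \textbf{4} (1994), 539--544.

\bibitem{dL} K. de Leeuw, \emph{On $L_p$ multipliers}, Ann. of Math. \textbf{81} (1965), 364--379.

\bibitem{Mi} B. S. Mityagin, \emph{Divergenz von Spektralentwicklungen in $L_p$-R\"aumen}, in Linear Operators and Approximation II, Birkh\"auser, 1974.

\bibitem{Po} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. \textbf{35} (1982), 653--696.

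\bibitem{dlS} M. de la Salle, \emph{Kakeya conjecture and high-rank lattice von Neumann algebras}, arXiv:2602.14623.

\bibitem{Sh} Z. Shang, \emph{A note on the KAM theorem for symplectic mappings}, J. Dynam. Differential Equations \textbf{12} (2000), 357--383.

\bibitem{Sha} H. S. Shapiro, \emph{Fourier multipliers whose multiplier norm is an attained value}, in Linear Operators and Approximation, Birkh\"auser, 1972.

\bibitem{So} C. D. Sogge, \emph{Hangzhou Lectures on Eigenfunctions of the Laplacian}, Princeton Univ. Press, 2014.

\bibitem{ST} R. J. Stanton and P. A. Tomas, \emph{Convergence of Fourier series on compact Lie groups}, Bull. Amer. Math. Soc. \textbf{82} (1976), 61--62.

\bibitem{SW} W. Stromquist and D. R. Woodall, \emph{Sets on which several measures agree}, J. Math. Anal. Appl. \textbf{108} (1985), 241--248.

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

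\end{thebibliography}

\end{document}
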